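\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Least-area clusters of six equal volumes are not spherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every least-area way of enclosing and separating six equal volumes in $\R^3$ has an interface which is not contained in a sphere or a plane.
\end{abstract}

\maketitle

\section*{Introduction}

A cluster of soap bubbles tends to enclose and separate given volumes of air with as little area as possible. Its films have constant mean curvature, and in the small clusters that one usually sees they are pieces of spheres or planes. Computer simulations by J.~M.~Sullivan \cite{S1}, \cite{S2} produced a cluster of six bubbles whose central film is a saddle. As E.~Milman points out in his survey \cite[Section~3]{Mi}, they suggest that a minimizing cluster of six bubbles in $\R^3$ need not have spherical interfaces.

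Here we prove that this is the case. Call a cluster \emph{spherical} if the interface between any two of its regions is contained in a sphere or a plane. Our result, Theorem~\ref{th:main}, says that no minimizing cluster of six equal, or nearly equal, volumes is spherical. Neither the regions nor the exterior are assumed to be connected.

Minimizers exist by the work of F.~Almgren \cite{A}, and J.~Taylor \cite{T} showed that they obey Plateau's laws. For two volumes the minimizer is the standard double bubble, by the theorem of M.~Hutchings et al.~\cite{HMRR}. E.~Milman and J.~Neeman \cite{MN} proved that a minimizing cluster of $k\le n$ bubbles in $\R^n$ is spherical and has connected regions, and they settled the triple bubble conjecture in $\R^3$. Sullivan's conjecture \cite{SM}, that the standard cluster is the only minimizer whenever $k\le n+1$, has been proved in recent preprints by Z.~Wang \cite{W}, Z.-F.~Xu \cite{X} and C.~Lu et al.~\cite{L}. So the minimizers in $\R^3$ are spherical for up to four bubbles. Our theorem shows that the structure theorem of \cite{MN} cannot be extended to six.

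The difficulty is that the minimizer is not known, so that all the spherical candidates have to be discarded, and these could have any number of components. We show that a spherical minimizer has connected regions and only one possible combinatorial type. For unit volumes, the area of such a cluster exceeds $24.3$. On the other hand, six bubbles placed at the vertices of an octahedron have area less than $24.24$.

Section~\ref{sec:pre} contains the notation, the regularity theorem, and a description of spherical minimizers by quadratic functions. In Section~\ref{sec:bound} we use the second variation of area to bound the number of components, which leaves two configurations. In Section~\ref{sec:discard} we show that the first one does not exist and we estimate the area of the second. The theorem is proved in Section~\ref{sec:proof}, and the last section discusses what remains open.

\section{Preliminaries}\label{sec:pre}

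\subsection{Notation}
A \emph{cluster} consists of six disjoint sets of finite perimeter $E_1,\dots,E_6\subset\R^3$, with positive finite volumes $V_1,\dots,V_6$. These sets and the exterior $E_0$ are its \emph{regions}. The \emph{interface} $\Sigma_{ij}$ is the common reduced boundary of $E_i$ and $E_j$, and the \emph{area} $A$ of the cluster is the sum of the areas of the $\Sigma_{ij}$, $i<j$. A \emph{minimizer} has least area among the clusters with its volumes.

From now on planes are regarded as spheres, and lines as circles. We put
\[
\theta=\arccos(1/3)=1.230959\ldots,
\]
and note that $5\theta<2\pi$. Homology is taken with real coefficients.

\subsection{Existence and regularity}

\begin{theorem}[\cite{A}, \cite{T}; see also {\cite[Section~2]{MN}}]\label{th:reg}
Minimizers exist for any given volumes. Their regions can be taken open, with $\Sigma=\bigcup\partial E_i$ compact and equal to the closure of the union of the interfaces. Near each of its points, $\Sigma$ is the image of one of the following cones by a $C^1$ diffeomorphism whose differential at the origin is an isometry: a plane, three half-planes meeting at $120$ degrees, or the cone over the edges of a regular tetrahedron. The interfaces are analytic, and there are numbers $\kappa_0=0,\kappa_1,\dots,\kappa_6$ such that $\Sigma_{ij}$ has mean curvature $\kappa_i-\kappa_j$ with respect to the normal pointing into $E_i$.
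\end{theorem}

The mean curvature is the average of the principal curvatures, so that the first variation of area is $A'=2\sum\kappa_iV_i'$. Applying this to dilations we get
\begin{equation}\label{eq:dil}
A=3\sum_{i=1}^6\kappa_iV_i.
\end{equation}

The components of the sets of points of the three kinds in Theorem~\ref{th:reg} are the \emph{films}, \emph{edges} and \emph{vertices}. A film has interior angle $\pi-\theta$ at each of its vertices. The components of $\R^3\setminus\Sigma$ are the \emph{chambers}. There are finitely many of them.

Near a point of $\Sigma$, any two of the sectors into which space is divided share a film, and so they belong to different chambers. Hence two chambers whose closures meet share a film. We call them \emph{neighbours}, and denote by $\Gamma$ the resulting connected graph on the set of chambers. For topological purposes we add $\infty$ to the unbounded chamber. The closure of any union of chambers is then a compact manifold with boundary in $\Sp^3$.

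We shall study the minimizers satisfying the condition
\begin{equation}\tag{S}
\text{the boundary of each chamber is contained in a union of at most six spheres.}
\end{equation}
Spherical minimizers satisfy (S), since each region has at most six interfaces. Under (S), every film of a chamber lies in one of the six spheres, by analyticity.

\subsection{Spheres and quadratic functions}
Let $\Q$ be the space of functions $u(x)=-\frac{\kappa}{2}|x|^2+b\cdot x+c$ on $\R^d$, and write $\kappa=\kappa(u)$. Except in Lemma~\ref{le:cycle}, we take $d=3$. The expression
\begin{equation}\label{eq:form}
\ip uv=\nabla u\cdot\nabla v+\kappa(u)\,v+\kappa(v)\,u
\end{equation}
does not depend on $x$, and defines a bilinear form of signature $(d+1,1)$ on $\Q$. A function changes sign exactly when $\ip uu>0$. Every sphere is the zero set of exactly two unit vectors $\pm w$. On it, $\nabla w$ is a unit normal, with mean curvature $\kappa(w)$.

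The function $n_p(x)=\frac12|x-p|^2$ and the constant $1$ are null vectors, and
\begin{equation}\label{eq:eval}
\ip{n_p}{u}=-u(p),\qquad \ip 1u=\kappa(u).
\end{equation}
Inversion about $p$ acts isometrically on $\Q$, sending $u$ to
\begin{equation}\label{eq:inv}
|y|^2\,u\big(p+y/|y|^2\big)=u(p)\,|y|^2+\nabla u(p)\cdot y-\kappa(u)/2.
\end{equation}

\subsection{Some properties of spherical minimizers}
Descriptions of clusters by quadratic functions were given by C.~Moukarzel \cite{Mo} in the plane and by Milman and Neeman \cite{MN}.

\begin{lemma}\label{le:pot}
Suppose that every film of a minimizer lies in a sphere. Then there are functions $u_\alpha\in\Q$, one for each chamber, equal to zero for the unbounded one, with the following property. If $\alpha$ and $\beta$ are neighbours, then $u_\alpha-u_\beta$ is a unit vector which vanishes on every film between them, and its gradient points into $\alpha$. Moreover, $\kappa(u_\alpha)=\kappa_i$ if $\alpha\subset E_i$.
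\end{lemma}

\begin{proof}
Each cooriented film determines a unit vector of $\Q$. Coorient cyclically the three films around an edge. The sum of their functions vanishes at a point of the edge together with its gradient, and has $\kappa=0$, so it is zero. A generic homotopy of loops avoids the vertices. Hence the functions of the films crossed by a generic loop add up to zero, and we can define $u_\alpha$ by adding them along a path from infinity to $\alpha$.
\end{proof}

In the rest of this section and in the next one we fix a minimizer satisfying (S). Its volumes are arbitrary.

\begin{lemma}\label{le:max}
If $\alpha$ is a chamber and $p\in\R^3\setminus\overline\alpha$, then $\alpha$ has a neighbour $\beta$ with $u_\beta(p)>u_\alpha(p)$.
\end{lemma}

\begin{proof}
Suppose not, and invert about $p$. The chamber becomes a bounded domain $\Omega$, and by \eqref{eq:inv} the functions $u_\alpha-u_\beta$ become convex, for all neighbours $\beta$.

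For almost every unit vector $e$, the maximum of $e\cdot x$ on $\overline\Omega$ is attained at only one point $q$. Near $q$ we have $\Omega=\{w_1>0,\dots,w_m>0\}$, where $m\le3$, the $w_j$ are convex, and the unit vectors $\nu_j=-\nabla w_j(q)$ form angles of $\pi/3$. The vector $e$ is a nonnegative combination of the $\nu_j$. If $q'$ is a common zero of $w_1,\dots,w_m$, convexity gives $\nu_j\cdot(q'-q)\ge0$ for all $j$, and so $e\cdot q'\ge e\cdot q$. Thus $q$ is the only point of $\overline\Omega$ lying on these $m$ spheres.

This forces $m=3$, and shows that $q$ is determined by a choice of three of the six spheres. So there are at most $20$ such points. The directions $e$ corresponding to one of them lie in an equilateral spherical triangle of side $\pi/3$, whose area is $3\theta-\pi$. Since $20\,(3\theta-\pi)<11.1<4\pi$, we have a contradiction.
\end{proof}

\begin{proposition}\label{pr:vor}
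Let $p\in\R^3$.
\begin{itemize}
\item[(i)] The largest of the numbers $u_\alpha(p)$ is attained exactly by the chambers with $p\in\overline\alpha$.
\item[(ii)] For every $t$, the set $\{\alpha:u_\alpha(p)>t\}$ is empty or connected in $\Gamma$.
\item[(iii)] Each chamber $\alpha$ has at most six neighbours, and it is the set where $u_\alpha>u_\beta$ for all of its neighbours $\beta$.
\item[(iv)] We have $\kappa_1,\dots,\kappa_6>0$, and $E_0$ is connected.
\end{itemize}
\end{proposition}

\begin{proof}
The chambers whose closures contain $p$ are mutual neighbours and have the same value at $p$. By Lemma~\ref{le:max}, any other chamber is joined to them by a path in $\Gamma$ along which the value at $p$ strictly increases. This gives (i) and (ii). The description of $\alpha$ in (iii) follows from (i) and Lemma~\ref{le:max}.

By (i), different neighbours of $\alpha$ give different unit vectors $u_\alpha-u_\beta$, all of them positive on $\alpha$. So they give different spheres, and there are at most six. Finally, if $\alpha$ is bounded, then $u_\alpha$ is positive on $\alpha$ and negative near infinity, whence $\kappa(u_\alpha)>0$.
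\end{proof}

\section{A bound on the number of chambers}\label{sec:bound}

We first determine the topology of the chambers and films. We need the following theorem of R.~Charney and M.~Davis \cite{CD}. Let $P$ be an intersection of finitely many closed half-spaces of hyperbolic space, with nonempty interior and not necessarily compact. Its \emph{polar dual} is the piecewise spherical complex whose cells are the sets of outer unit normals at the faces of $P$. The theorem states that this complex is CAT(1). In particular, its closed curves of length less than $2\pi$ are contractible.

Given a finite family of closed balls, say that two of them are \emph{joined} if their boundaries cross transversally at a point outside all the other balls. Their \emph{angle} is the one between their outer normals at that point.

\begin{lemma}\label{le:cycle}
Consider a finite family of closed balls in $\R^d$, $d=2,3$, and a cycle of successively joined balls whose angles add up to less than $2\pi$. Then the closed polygon through the centres of the cycle is contractible in the union of the family.
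\end{lemma}

\begin{proof}
Write the balls as $\{w_i\le0\}$, with $w_i\in\Q$ unit vectors. The positive functions $z\in\Q$ with $\ip zz=-1$ form a hyperbolic space, whose ideal points are represented by the $n_p$ and by $1$. Let $P=\{z:\ip z{w_i}\le0\text{ for all }i\}$. It has nonempty interior, since $\ip1{w_i}<0$.

If two balls are joined at $p$, then \eqref{eq:eval} shows that, near the ideal point $n_p$, only their two inequalities matter. Hence $P$ has a face of codimension two, whose dual cell is an arc from $w_i$ to $w_j$. By \eqref{eq:form}, the length of this arc is the angle of the two balls. So our cycle is contractible in the polar dual.

A point of the polar dual is a unit vector $w$ which is a nonnegative combination of the $w_i$. Then $\{w\le0\}$ is a ball contained in the union of the family. Sending $w$ to the centre of this ball gives a continuous map which takes the cycle to the polygon.
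\end{proof}

\begin{lemma}\label{le:tunnel}
Every chamber satisfies $H_1(\overline\alpha)=0$, and two neighbours share exactly one film.
\end{lemma}

\begin{proof}
After an inversion about a point of $\alpha$, its complement $Z$ is a union of at most six closed balls, by Proposition~\ref{pr:vor}(iii). By part (i) of that proposition, two balls which form an edge of $\partial Z$ are joined, with angle $\pi/3$.

The Mayer--Vietoris sequence in $\Sp^3$ shows that $H_1(Z)$ is generated by loops in $\partial Z$. As the balls are convex, a generic loop is homotopic in $Z$ to the polygon through the centres of the balls that it visits. Hence $H_1(Z)$ is generated by polygons of simple cycles, whose angles add up to at most $2\pi$.

Now increase all the radii by a small $\varepsilon>0$. Joined balls remain joined. Their angles decrease, because for radii $R$, $R'$ and centres at distance $D$ the cosine of the angle is $1-(D^2-(R-R')^2)/(2RR')$. By Lemma~\ref{le:cycle}, the polygons are contractible in the $\varepsilon$-neighbourhood of $Z$, which retracts onto $Z$. So $H_1(Z)=0$, and $H_1(\overline\alpha)=0$ by Alexander duality.

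Let $\beta$ be a neighbour of $\alpha$. The union $F$ of the films between them is the part of the sphere $\{u_\alpha=u_\beta\}$ where $u_\alpha>u_\gamma$ for all the other neighbours $\gamma$ of $\alpha$. After an inversion about a point of $F$, the complement of $F$ in that sphere is a union of at most five closed discs in a plane. Two discs which form a vertex of $F$ are joined, with angle $\theta$. Since $5\theta<2\pi$, the same argument shows that this union has $H_1=0$. Hence $F$ is connected.
\end{proof}

The next lemma is a version of the sliding argument of J.~Foisy et al.~\cite{F}.

\begin{lemma}\label{le:slide}
Let $\mathcal S$ consist of one chamber, of two neighbours, or of three chambers with a common edge. Let $L$ be, respectively, $\R^3$, the sphere of the film, or the circle of the edge. Divide the remaining chambers into two families, and let $X$, $X'$ be the closures of their unions. If $X$ and $X'$ are disjoint, then they cannot both meet $L$.
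\end{lemma}

\begin{proof}
Suppose they do. One of them, say $X$, is bounded. There is a path of rigid motions $\phi_t$, starting at the identity and preserving the functions $u_\alpha-u_\beta$ for $\alpha,\beta\in\mathcal S$, which takes a point of $X\cap L$ to a point of $X'\cap L$.

Move the chambers of $X$ by $\phi_t$, leave those of $X'$ fixed, and assign every other point to the chamber $\alpha\in\mathcal S$ for which $u_\alpha$ is largest. For $t=0$ this is the given cluster, by Proposition~\ref{pr:vor}. The partition of space defined by the functions $u_\alpha$, $\alpha\in\mathcal S$, is invariant under $\phi_t$. So the volumes and the area do not change before the first time $t_0$ at which $\phi_t(X)$ touches $X'$, and the cluster at time $t_0$ is a minimizer.

The contact set has zero area, since otherwise the area would drop at $t_0$. Hence the boundaries of $\phi_{t_0}(X)$ and $X'$ both belong to the boundary set of this minimizer. Near a contact point, each of the two sets then contains one of the sectors given by Theorem~\ref{th:reg}. These sectors share a film, so the contact set has positive area, a contradiction.
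\end{proof}

\begin{proposition}\label{pr:top}
The boundary of each chamber is a topological sphere, each film is a disc with at most five sides, and three chambers have at most one common edge. A chamber has $m\ge4$ neighbours, and its edges correspond to $3m-6$ different adjacent pairs of these neighbours.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:slide}, the complement of $\overline\alpha$ is connected. Together with Lemma~\ref{le:tunnel}, this shows that $\overline\alpha$ is acyclic and $\partial\alpha$ is a sphere.

We now apply the same argument twice. The first time we take $B=\overline\alpha$ and $C=\overline\beta$, for two neighbours. The second time we take $B=\overline\alpha\cup\overline\beta$ and $C=\overline\gamma$, for three chambers with a common edge. Here $B$ is acyclic by the outcome of the first step.

In both cases $F=B\cap C$ is a connected surface, and $H_2(B\cup C)\cong H_1(F)$. Suppose that $H_1(F)\ne0$. Then the complement of $B\cup C$ is disconnected. The closure of each of its components meets $B$, because the complement of $C$ is connected. So it contains a component of $\partial B\setminus F$, and therefore a boundary curve of $F$. In the first case this curve lies in $L$. In the second case $F$ consists of two discs glued along some arcs of $L$, and the curve contains an endpoint of one of these arcs. This contradicts Lemma~\ref{le:slide}. Hence $H_1(F)=0$.

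Since there are at least seven chambers, a film is not a whole sphere, and so it is a disc. From the second case, three chambers have at most one common edge. This edge is not a closed curve, for then the three discs that it bounds would leave room for only three chambers. The sides of the film between $\alpha$ and $\beta$ thus correspond to different neighbours of $\alpha$ other than $\beta$, and there are at most five.

Euler's formula on $\partial\alpha$ gives $3m-6$ edges, so that $m\ge3$. If $m=3$, the same four chambers meet at both vertices of $\alpha$. The edge of any three of them must join these two vertices. Their six films are then bigons, and form the whole boundary of the four chambers. This is impossible, since there are other chambers.
\end{proof}

Variations which are constant on the boundary of each component were used by A.~Ca\~nete and M.~Ritor\'e \cite[Lemma~2.1]{CR} to bound the number of components of the region of largest pressure in a planar partition. In our situation, the bound on the number of sides makes them effective for all the chambers at once.

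\begin{proposition}\label{pr:conn}
All the regions are connected.
\end{proposition}

\begin{proof}
Choose a number $h_\alpha$ for each chamber, equal to zero for the unbounded one. Replace $\alpha$ by the set where $u_\alpha+h_\alpha$ is the largest of the functions $u_\beta+h_\beta$. At each point, the largest functions $u_\beta$ have affinely independent gradients. So, by Proposition~\ref{pr:vor}, we get a smooth deformation of the cluster for small $h$. We claim that
\[
J(h)=A-2\sum_{i=1}^6\kappa_iV_i,
\]
with the $\kappa_i$ kept fixed, has a strict local maximum at $h=0$.

For the film $f$ between $\alpha$ and $\beta$, put $w_f=u_\alpha-u_\beta$, $\kappa_f=\kappa(w_f)$, $h_f=h_\alpha-h_\beta$ and $\nu_f=-\nabla w_f$. Along the path $th$, this film lies in $\{w_f+th_f=0\}$, where $|\nabla w_f|=\sigma_f:=(1+2t\kappa_fh_f)^{1/2}$. Its mean curvature is $\kappa_f/\sigma_f$ and its normal speed is $h_f/\sigma_f$. Therefore
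\[
\frac{d}{dt}J(th)=\sum_f2\Big(\frac{\kappa_f}{\sigma_f}-\kappa_f\Big)\frac{h_f}{\sigma_f}\,|f|+\sum_{\text{edges}}\int Y\cdot\sum_f\eta_f,
\]
where $|f|$ is the area of the film, $\eta_f$ is its outer conormal, and $Y$ is the velocity of the edge.

Coorient cyclically the three films at an edge. Their gradients add up to zero, so that $\sum\sigma_f\eta_f=0$ and $\sum\eta_f=-t\sum\kappa_fh_f\eta_f+O(t^2)$. In particular, $h=0$ is a critical point. At $t=0$ we have $Y\cdot\nu_f=h_f$, and the curvature vector $K$ of the edge satisfies $K\cdot\nu_f=-\kappa_f$. The determinant $(K\cdot\nu_f)(Y\cdot\eta_f)-(Y\cdot\nu_f)(K\cdot\eta_f)$ is the same for the three films, and $\sum h_f=0$. Hence
\[
-\sum_f\kappa_fh_f\,Y\cdot\eta_f=\sum_fh_f^2\,K\cdot\eta_f.
\]
Now $-K\cdot\eta_f$ is the geodesic curvature $k_g$ of $\partial f$. If $f$ has $n_f$ sides, the Gauss--Bonnet theorem yields
\[
\frac{d^2}{dt^2}\Big|_{t=0}J(th)=-\sum_fh_f^2\Big(2\kappa_f^2|f|+\int_{\partial f}k_g\Big)=-\sum_fh_f^2\big(\kappa_f^2|f|+2\pi-n_f\theta\big).
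\]
Since $n_f\le5$, this is negative for $h\ne0$, and the claim follows.

The differential at $h=0$ of the volumes of the bounded chambers is the matrix of the positive definite form $\sum_f|f|\,h_f^2$. So these volumes are local coordinates. If there were more than six bounded chambers, we could find arbitrarily small $h\ne0$ preserving $V_1,\dots,V_6$. The corresponding clusters would have less area.
\end{proof}

We may now label the chambers by $0,\dots,6$.

\begin{lemma}\label{le:types}
The pairs of regions which are not neighbours form one of the following configurations:
\begin{itemize}
\item[(I)] two disjoint pairs;
\item[(II)] three pairs $ab$, $bc$, $cd$, where $a,b,c,d$ are different.
\end{itemize}
\end{lemma}

\begin{proof}
Call these pairs \emph{missing}. For six mutual neighbours, the differences $u_i-u_j$ would span a positive definite subspace of $\Q$ of dimension five, which does not exist. So no region belongs to all the missing pairs.

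By Proposition~\ref{pr:top}, a region belongs to at most two missing pairs. If it belongs to exactly one, then at most one pair of its neighbours is missing. If it belongs to two, then no pair of its neighbours is missing, and it is combinatorially a tetrahedron. In particular, if the missing pairs are disjoint, there are exactly two of them.

Otherwise, let $ab$ and $bc$ be missing. Then every missing pair meets $\{a,c\}$, and one of them does not contain $b$. If $ac$ is missing, then $a$, $b$, $c$ are tetrahedra with the same four neighbours. The edge common to three of these neighbours would have three endpoints, which is absurd. So we may assume that $cd$ is missing, with $d\ne a,b$. Every missing pair now meets $\{b,d\}$ as well, and the only further possibility is $ad$. In that case $a,b,c,d$ would be tetrahedra, and the edge common to the other three regions would have four endpoints.
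\end{proof}

\section{Impossible and non-minimizing configurations}\label{sec:discard}

\begin{proposition}\label{pr:I}
No minimizer satisfying {\rm(S)} has configuration {\rm(I)}.
\end{proposition}

\begin{proof}
Let $a_+a_-$ and $b_+b_-$ be the missing pairs, and let $t_1,t_2,t_3$ be the other regions. Subtract $(u_{t_1}+u_{t_2}+u_{t_3})/3$ from the seven functions, and call the results $A_\pm$, $B_\pm$, $T_j$. The $T_j$ are the vertices of a centred equilateral triangle of side $1$. The vectors $A_\pm$, $B_\pm$ are orthogonal to them and have square norm $2/3$, and the four products $\ip{A_\pm}{B_\pm}$ equal $1/6$.

Write $A_\pm=P\pm P'$ and $B_\pm=R\pm R'$. Then $P'$ and $R'$ are orthogonal to each other and to $P$ and $R$. They have positive square norm, because they change sign. So the orthogonal complement of $T_1,T_2,P',R'$ is spanned by a positive function $w$ with $\ip ww=-1$, and $P=pw$, $R=-qw$ with $pq=1/6$. Exchanging the two pairs if necessary, we assume $p,q>0$. Note that $\ip{R'}{R'}=\frac23+q^2$.

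Since evaluation at a point is given by a null vector, we have everywhere
\[
w^2=2\sum_jT_j^2+\frac{(P')^2}{\ip{P'}{P'}}+\frac{(R')^2}{\ip{R'}{R'}}.
\]
By Proposition~\ref{pr:top}, all nine adjacent pairs of neighbours of $b_+$ give edges. At a point of the edge common to $b_+$, $t_1$, $t_2$ we have $T_1=T_2=B_+\ge\max A_\pm\ge pw$. There $2\sum T_j^2=12\,T_1^2\ge12p^2w^2$ and $R'\ge(p+q)w$. Hence
\[
12p^2+\frac{(p+q)^2}{\frac23+q^2}\le1.
\]
As $pq=1/6$, this reduces to $9p^2\le0$, a contradiction.
\end{proof}

To estimate the area in configuration (II) we express volumes as Gaussian integrals. A related formula, for standard clusters on the sphere, is \cite[Lemma~2.4]{L}. Put $\lambda=(2\pi)^{3/2}$. Given a probability space, let $\mu$ be the product of its measure with $\lambda s^2\,ds$ on $(0,\infty)$.

\begin{lemma}\label{le:gauss}
Let $u_i\in\Q$, $i\in C$, be functions whose differences are unit vectors, and put $\kappa_i=\kappa(u_i)$. Let $(g_i)$ be a centred Gaussian vector with $\E(g_i-g_j)^2=1$ for $i\ne j$. Then the volume of the set of points $x\in\R^3$ where the numbers $u_i(x)$ are in a given order equals the $\mu$-measure of the set where the numbers $g_i-s\kappa_i$ are in that order.
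\end{lemma}

\begin{proof}
The differences $u_i-u_j$ span a positive definite subspace. So they are orthogonal to a positive function $w$ with $\ip ww=-1$, which has the form $w=(r_0^2+|x-x_0|^2)/(2r_0)$. Take an orthonormal basis $f_1,\dots,f_4$ of $w^\perp$. Then $\omega=(f_1,\dots,f_4)/w$ is an inverse stereographic projection onto $\Sp^3$, with conformal factor $1/w$.

Let $k=(\kappa(f_1),\dots,\kappa(f_4))$. Expanding the null vector $1$ in our basis gives $1/w=|k|+k\cdot\omega$, so that $dx=(|k|+k\cdot\omega)^{-3}d\omega$. There are points $y_i\in\R^4$, at mutual distance $1$, with
\[
u_i-u_j=w\,(y_i-y_j)\cdot\omega,\qquad\kappa_i-\kappa_j=(y_i-y_j)\cdot k.
\]
We may take $g_i=y_i\cdot G$, where $G$ is a standard Gaussian vector in $\R^4$. It is then enough to check that, under $\mu$, the direction of $G-sk$ has density $(|k|+k\cdot\omega)^{-3}$.

By scaling $s$ we may assume $|k|=1$. Put $\ell=k\cdot\omega$. With the substitution $r=\varrho e^\tau$, $s=\varrho e^{-\tau}$, the density is
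\[
\frac{\lambda}{4\pi^2}\int_0^\infty\!\!\int_0^\infty s^2r^3e^{-(r^2+s^2)/2-rs\ell}\,dr\,ds
=\frac{\Gamma(7/2)}{\sqrt{2\pi}}\int_{-\infty}^\infty\frac{\cosh\tau\,d\tau}{(1+\ell+2\sinh^2\tau)^{7/2}}=\frac1{(1+\ell)^3}.\qedhere
\]
\end{proof}

We also need three explicit clusters. Place unit balls at the vertices of an equilateral triangle, a regular tetrahedron or a regular octahedron of edge $1$, and assign each point of their union to the nearest vertex. Let $W_3$, $W_4$, $W_6$ be the respective volumes of one of the bubbles so obtained.

\begin{lemma}\label{le:explicit}
We have
\begin{align*}
W_3&=\tfrac{19}{12}(\pi-\theta)+\tfrac{\sqrt2}{18}=3.10373\ldots,\\
W_4&=\tfrac{49}{48}(2\pi-3\theta)+\tfrac{5\sqrt2}{48}=2.79158\ldots,\\
W_6&=\tfrac1{12}(19\pi-27\theta)+\tfrac{\sqrt2}{6}=2.44023\ldots
\end{align*}
The octahedral cluster, rescaled to have unit volumes, has area $18\,W_6^{1/3}<24.24$.
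\end{lemma}

\begin{proof}
Regard the triangle as a polyhedron with two faces. In the three cases, the vertices of the polyhedron have degree $m=2,3,4$, the dihedral angle is $\delta=0,\theta,\pi-\theta$, and the inradius is $r=0,\sqrt6/12,\sqrt6/6$.

A bubble has $m$ flat faces, and one spherical face with $m$ sides. The corners of the latter are apexes of regular tetrahedra erected on the faces of the polyhedron, and have interior angle $\pi-\theta$. Each side is an arc of radius $\sqrt3/2$ and angle $\varphi=2\pi-2\theta-\delta$, centred at the midpoint of an edge. Its geodesic curvature is $-1/\sqrt3$. A flat face consists of the sector over this arc and two triangles of base $\sqrt{2/3}+r$ and height $1/(2\sqrt3)$. So the spherical and the flat faces have areas
\[
O=2\pi-m\theta+\frac{m\varphi}2,\qquad I=\frac{3\varphi}8+\frac{\sqrt{2/3}+r}{2\sqrt3}.
\]
The flat faces are at distance $1/2$ from the centre of the ball, so the volume is $(O+mI/2)/3$. This gives the three formulas. The octahedral cluster has area $6\,O+12\,I=18\,W_6$.
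\end{proof}

\begin{proposition}\label{pr:II}
If a minimizer satisfying {\rm(S)} has configuration {\rm(II)}, and all its volumes are at least $1$, then $A>24.3$.
\end{proposition}

\begin{proof}
Let $T$ be the set of the three regions other than $a,b,c,d$. The maximal sets of mutual neighbours, and two of their intersections, are
\[
C_1=T\cup\{b,d\},\quad C_2=T\cup\{d,a\},\quad C_3=T\cup\{a,c\},\quad D_1=T\cup\{d\},\quad D_2=T\cup\{a\}.
\]
For $\xi=(\xi_0,\dots,\xi_6)$ define
\[
M(\xi)=\max_{C_1}\xi+\max_{C_2}\xi+\max_{C_3}\xi-\max_{D_1}\xi-\max_{D_2}\xi.
\]
This is an inclusion--exclusion expression of the kind studied in \cite{NW}, \cite{E}.

The disconnected sets of vertices of $\Gamma$ are those in $\mathcal D=\{ab,bc,cd,abc,bcd\}$. For a nonempty set of vertices, count the $C_j$ that it meets and subtract the number of $D_j$ that it meets. The result is $2$ if the set is in $\mathcal D$, and $1$ otherwise. Hence
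\begin{equation}\label{eq:delta}
M(\xi)=\max\xi+\Delta(\xi),\qquad\Delta(\xi)=\big|\{t\in\R:\{i:\xi_i>t\}\in\mathcal D\}\big|\ge0.
\end{equation}

Let $g$ be a centred Gaussian vector with $\E(g_i-g_j)^2=1$ whenever $i$ and $j$ are neighbours, and put
\begin{equation}\label{eq:e}
e=2\lambda\int_0^\infty\E\big[M(g-s\kappa)-g_0\big]\,s\,ds,\qquad\kappa=(0,\kappa_1,\dots,\kappa_6).
\end{equation}
Each maximum in $M$ involves only mutual neighbours. So $e$ does not depend on the choice of $g$, and we shall use two different choices.

\smallskip
\emph{Step 1. We have $e=\sum\kappa_iV_i$.} Let $u=(u_0,\dots,u_6)$. At almost every point $x$ the numbers $u_i(x)$ are different, and then $\Delta$ vanishes near $u(x)$, by Proposition~\ref{pr:vor}(ii). Hence $\partial_iM(u)$ is almost everywhere the characteristic function of $E_i$.

Write $M(\xi)-\xi_0$ as a sum of three nonnegative terms. The first is $\max_{C_j}\xi-\xi_0$, for some $C_j$ containing $0$, and the other two have the form $\max_{C_k}\xi-\max_{D_l}\xi$ with $D_l\subset C_k$. For each term, both its gradient and whether it vanishes are determined by the order of the coordinates in a set of mutual neighbours. Away from ties, the gradient is zero where the term vanishes.

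For $x\in E_0$ all three terms vanish at $u(x)$, since their sum does. By Lemma~\ref{le:gauss}, they vanish at $g-s\kappa$ outside a set of finite $\mu$-measure. Being piecewise linear in $s$, they almost surely vanish for large $s$. Applying the same lemma to each term we get
\[
V_i=\int\partial_iM(g-s\kappa)\,d\mu,\qquad i=1,\dots,6.
\]
Multiplying by $\kappa_i$, adding, and integrating by parts in $s$, we obtain \eqref{eq:e}.

\smallskip
\emph{Step 2. To bound $e$ from below we may assume $0\in T$.} Take the $g_i$ independent, with variance $1/2$. Fix $s>0$ and $t$, and let $p_i$ be the probability that $g_i-s\kappa_i>t$. The probability that $\{i:g_i-s\kappa_i>t\}$ belongs to $\mathcal D$ is
\[
\prod_{i=0}^6(1-p_i)\ \sum_{S\in\mathcal D}\ \prod_{i\in S}\frac{p_i}{1-p_i}.
\]
Since $\kappa_i>0$ for $i\ge1$, we have $p_i\le p_0$. So, if $0\notin T$, exchanging the positions in $\Gamma$ of $0$ and of an element of $T$ does not increase this probability. By \eqref{eq:delta}, it does not increase the integral \eqref{eq:e}. In Steps 3 and 4 we use only this integral and the positivity of $\kappa_1,\dots,\kappa_6$.

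\smallskip
\emph{Step 3. Separation of the $\kappa_i$.} Let $G$, $G'$ be independent standard Gaussian vectors in $\R^2$. For $j\in T$ put $g_j=\tau_j\cdot G$, where the $\tau_j$ are the vertices of a centred equilateral triangle of side $1$. Let $\psi=\arccos(1/4)$. Define $g_b,g_d,g_a,g_c$ as the products of $G'$ with the vectors of length $\sqrt{2/3}$ and arguments $0,\psi,2\psi,3\psi$, respectively. This is an admissible choice of $g$.

Let $N$ be the index of the largest $g_i$. By \eqref{eq:delta}, we have $M(g-s\kappa)-g_0\ge(g_N-g_0-s\kappa_N)_+$. Integrating,
\begin{equation}\label{eq:sep}
e\ge\sum_{i=1}^6\frac{v_i}{\kappa_i^2},\qquad v_i=\frac\lambda3\,\E\big[(g_i-g_0)^3;\,N=i\big].
\end{equation}

\smallskip
\emph{Step 4. Estimate of the $v_i$.} Let $C$ be one of the sets $C_j$, $D_j$, and let $i\in C$, $i\ne0$. Apply Lemma~\ref{le:gauss} to the function $0$ and the functions $(1-|x-z|^2)/2$, where $z$ runs over the vertices of a tetrahedron or a triangle of edge $1$. It shows that $\frac\lambda3\E[(g_i-g_0)^3;\,g_i=\max_Cg]$ equals $W_4$ if $C=C_j$, and $W_3$ if $C=D_j$. Therefore
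\begin{equation}\label{eq:three}
\frac\lambda3\,\E\big[(g_i-g_0)^3\,\partial_iM(g)\big]=
\begin{cases}
W_4,&i=b,c,\\
2W_4-W_3,&i=a,d,\\
3W_4-2W_3,&i\in T\setminus\{0\}.
\end{cases}
\end{equation}

The characteristic function of $\{N=i\}$ is $\partial_iM(g)-\partial_i\Delta(g)$, so we must examine $\Delta$. Since $\sum_{j\in T}g_j=0$ and $g_a+g_b=g_d/2$, the average of $g$ on $\{a,b\}$ equals its average on $T\cup\{d\}$. So $\{i:g_i>t\}$ is never $ab$ or $abc$. By symmetry it is never $cd$ or $bcd$. Hence, almost surely, $\Delta$ vanishes near $g$ unless $g_b$ and $g_c$ are the two largest coordinates. In that case $\Delta$ is the difference between the second and the third largest.

It follows that $v_i$ is at least \eqref{eq:three} for $i\ne b,c$. By symmetry, $v_b=v_c=W_4-\varepsilon$, where
\[
\varepsilon=\frac\lambda3\,\E\Big[(g_c-g_0)^3;\ g_b>g_c>\max_Tg\Big].
\]
Given $g_c=y>0$, the condition $\max_Tg<y$ confines $G$ to a triangle of area $9\sqrt3\,y^2$. On it, $(y-g_0)/(3y)$ is a barycentric coordinate, whose cube has mean $1/10$. The density of $G$ is at most $1/(2\pi)$. Thus
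\[
\varepsilon\le\frac\lambda3\cdot\frac{9\sqrt3}{2\pi}\cdot\frac{27}{10}\ \E\big[g_c^5;\ g_b>g_c>0\big].
\]
On the last event $g_c=\sqrt{2/3}\,|G'|\sin\varphi$, where $\varphi$ is a polar angle for $G'$ and $0<\varphi<(3\psi-\pi)/2<0.41$. As $\E|G'|^5=15\sqrt{\pi/2}$, we get
\[
\varepsilon\le35.2\cdot\Big(\frac23\Big)^{5/2}\cdot\frac{15\sqrt{\pi/2}}{2\pi}\cdot\frac{0.41^6}{6}<0.031.
\]
By Lemma~\ref{le:explicit}, two of the $v_i$ exceed $2.76$, two others exceed $2.479$, and the last two exceed $2.167$.

\smallskip
Finally, \eqref{eq:dil}, Step 1, \eqref{eq:sep} and the inequality between the arithmetic and geometric means give
\[
A=e+2\sum_{i=1}^6\kappa_iV_i\ge\sum_{i=1}^6\Big(\frac{v_i}{\kappa_i^2}+2\kappa_i\Big)\ge3\sum_{i=1}^6v_i^{1/3}>6\,(1.4027+1.3533+1.2940)=24.3.\qedhere
\]
\end{proof}

\section{Proof of the theorem}\label{sec:proof}

\begin{theorem}\label{th:main}
Consider a least-area cluster in $\R^3$ for six equal volumes or, more generally, for six volumes whose ratios are at most $1+10^{-4}$. Then some interface is not contained in a sphere or a plane. In fact, the boundary of some chamber is not contained in a union of six spheres or planes.
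\end{theorem}

\begin{proof}
Rescale so that the smallest volume is $1$, and suppose that the cluster satisfies (S). By Lemma~\ref{le:types} it has configuration (I) or (II). Proposition~\ref{pr:I} excludes the first one, and so $A>24.3$ by Proposition~\ref{pr:II}.

Now take the octahedral cluster with unit volumes, and adjust the volumes by adding at most five distant balls, each of volume at most $10^{-4}$. By Lemma~\ref{le:explicit}, this competitor has area less than
\[
24.24+5\,(36\pi)^{1/3}\,10^{-8/3}<24.3,
\]
which contradicts minimality. Hence (S) fails, and in particular the cluster is not spherical.
\end{proof}

\section{Final remarks}

Theorem~\ref{th:main} concerns interfaces, as does the structure theorem of \cite{MN}. If every chamber of the minimizer has at most six neighbours, then Lemma~\ref{le:pot} gives more: some individual film is not a piece of a sphere or a plane. This applies in particular if the regions, including the exterior, are connected, as they are expected to be \cite{SM}. We have not excluded a minimizer with a disconnected region in which each film is spherical, but some interface has films on different spheres.

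The octahedral cluster is not itself a minimizer, because its six bubbles meet at the centre, against Theorem~\ref{th:reg}. Opening this point into a four-sided film suggests the following.

\begin{conjecture}
The least-area cluster of six equal volumes in $\R^3$ consists of two bubbles, separated by a saddle-shaped quadrilateral, and a ring of four bubbles around them.
\end{conjecture}

In view of \cite{W}, \cite{X} and \cite{L}, the least number of bubbles for which a minimizer in $\R^3$ can fail to be spherical is five or six. We do not know which.

\end{document}
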